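\documentclass[leqno,12pt]{article}
\usepackage{amssymb,amsmath}
\title{The Todd class of a toroidal variety,\\ with an intrinsic Danilov condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newenvironment{proof}{{\bf Proof. }}{$\Box$\par\medskip}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CO}{{\cal O}}
\newcommand{\CM}{{\cal M}}
\newcommand{\CN}{{\cal N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\divi}{\operatorname{div}}
\newcommand{\Td}{\operatorname{Td}}
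\newcommand{\td}{\operatorname{td}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\f}{{\mathfrak f}}
\newcommand{\p}{{\mathfrak p}}
\begin{document}
\maketitle

\begin{abstract}
We prove a local Riemann--Roch formula for every toroidal variety.
Arbitrary cones, self-intersections and monodromy are allowed. Each
stratum contributes an analytic function of its normal classes, and
this function depends only on the \emph{isomorphism class} of its
cone. The same functions give a local Euler--Maclaurin formula for
rational polytopes in which every term is invariant under
$GL_d(\Z)$.
\end{abstract}

\section{Introduction}

Danilov \cite{danilov} asked whether the Todd class of a toric
variety is a combination of the orbit closures in which the
coefficient of an orbit depends only on its cone. Morelli
\cite{morelli} and Pommersheim--Thomas \cite{pomm} showed that it is.
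Berline and Vergne \cite{BV} obtained the equivariant statement, with
the analytic coefficients of \cite{EML}.

In these solutions all cones lie in one lattice, which carries an
auxiliary structure such as a flag or a scalar product. The
coefficient of a cone depends on its position, so it is not an
invariant of the singularity. For numerical coefficients this cannot
be avoided: $\PP_2$ and $\PP_1\times\PP_1$ both have Todd genus $1$,
and they have respectively three and four fixed points, all with
isomorphic cones. This dependence is an obstacle as soon as one leaves
toric geometry. The cones of a toroidal variety, for instance of a
compactified locally symmetric space or of the total space of a
degeneration, lie in no common lattice, and monodromy can act on them.

Here we remove both the auxiliary structure and the torus. To a cone
$\sigma$ with its lattice we attach a germ of analytic function
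$\nu(\sigma)$, with rational Taylor coefficients, by a recursion over
the flags of faces of $\sigma$. If $X$ is any toroidal variety, with
logarithmic tangent bundle $T_X^{\log}$, we prove that its
Baum--Fulton--MacPherson Todd class is
\begin{equation}\label{intro}
\td(X)=\Td(T_X^{\log})\cap\sum_O\nu(\sigma_O)\cap[\bar O]
\qquad\mbox{in } A_*(X)_\Q .
\end{equation}
The sum is over the strata $O$, the cone $\sigma_O$ describes the
singularity transverse to $O$, and $\nu(\sigma_O)$ is evaluated on
canonical normal classes of $\bar O$ (Definition \ref{cap}). The
coefficient $\nu(\sigma)$ \emph{depends only on the isomorphism class
of $\sigma$}. We call this the intrinsic Danilov condition. Together
with (\ref{intro}) it determines $\nu$. Theorem \ref{main} is somewhat
more general: it computes the Todd class of $\CO_X(\lfloor B\rfloor)$
for every $\Q$-Cartier divisor $B$ supported on the boundary.

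The simplest case is that of a smooth variety with a smooth boundary
$D$. One has
$$
\nu(\{0\})=1,\qquad
\nu(\R_+)(x)=\frac1{1-e^x}+\frac1x=\frac12-\frac x{12}+\cdots,
$$
the variable $x$ stands for the conormal class $-D$, and
(\ref{intro}) is the identity
$\Td(T_X)=\Td(T_X^{\log})\,D/(1-e^{-D})$. For a cone of dimension
two, $\nu(\sigma)(0)$ is $\frac14$ plus a Dedekind sum. For the cone
of a threefold node it is $\frac16$.

\bigskip

When $X$ is smooth with normal crossing boundary, (\ref{intro}) is a
well-known consequence of the residue sequence; see \cite{BMP} for a
recent use of such expansions along strata. For simplicial cones,
$\nu$ is one of the finite sums familiar from orbifold Riemann--Roch
formulas \cite{kawasaki,reid,BriVer1}. What is new is the treatment
of arbitrary cones, on varieties without group action. For toric
varieties, the formula of Brylinski--Zhang \cite{BZ} is also
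intrinsic, but its coefficients have poles and it holds only after
localization.

As in \cite{BZ,BV}, we push forward from a resolution. On the
resolution we use a form of the square-free rewriting of
\cite{pomm,thomas}. The proofs of \cite{pomm,BV} then rest on the
additivity of the coefficients under subdivision. Intrinsic
coefficients cannot be additive, since a unimodular cone is the union
of two copies of itself. The substitute is Proposition
\ref{subdivide}, whose proof is modelled on Brion's push-forward of
piecewise polynomials \cite{brion96}. We obtain no information on the
signs of the terms of (\ref{intro}), so the positivity questions
attached to Danilov's problem are not addressed.

\bigskip

For a rational polytope $\p$ and a polynomial $\varphi$, the
counterpart of (\ref{intro}) is
\begin{equation}\label{introEML}
\sum_{m\in\p\cap\Z^d}\varphi(m)=
\sum_{\f}\nu(\sigma_\f,a_\f)\Big(\frac{\partial}{\partial h}\Big)
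\int_{\f(h)}\varphi\;\bigg|_{h=0}.
\end{equation}
Here $\f$ runs over the faces, $\sigma_\f$ is the normal cone, $a_\f$
records the position of $\f$ relative to the lattice, and $\f(h)$ is a
canonical transverse displacement of $\f$ (Theorem \ref{EMLtheorem}).
The idea of differentiating with respect to displacements is due to
Khovanskii--Pukhlikov \cite{KP}. For simple lattice polytopes, a
formula with one term per face was given by Cappell--Shaneson
\cite{CS}. For arbitrary polytopes, formulas using a deformation of
the whole polytope or non-canonical operators are in
\cite{BriVer2,CMSS}, and the local formula of \cite{EML} uses a scalar
product.

\section{Definitions and notations}

\subsection{Cones}

A \emph{cone} is a pointed rational polyhedral cone $\sigma$, together
with a lattice $N_\sigma$ in its linear span $\lin(\sigma)$. We write
$M_\sigma$ for the dual lattice and $\sigma^*$ for the dual cone.
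Subcones receive the induced lattice. If $\beta$ is a face of
$\sigma$, then $\sigma/\beta$ is the image of $\sigma$ in
$\lin(\sigma)/\lin(\beta)$, with the quotient lattice. The primitive
generator of an edge $\rho$ is denoted by $v_\rho$. A \emph{marked
cone} is a pair $(\sigma,a)$ with $a\in M_\sigma\otimes\Q$. Subcones
are marked by the restriction of $a$, again denoted by $a$.

For $\xi\in\lin(\sigma)$ put
$$
s(\sigma,a)(\xi)=\sum_{m\in M_\sigma\cap(a+\sigma^*)}e^{\la m-a,\xi\ra},
\qquad
i(\sigma)(\xi)=\int_{\sigma^*}e^{\la m,\xi\ra}dm,
$$
where $dm$ is normalized by $M_\sigma$. Both converge when $-\xi$ is
interior to $\sigma$, and both extend meromorphically. Suppose that
$\gamma$ is \emph{unimodular}, that is, its $v_\rho$ form a basis of
$N_\gamma$, and let $x_\rho$ be the dual basis. Then
\begin{equation}\label{unimodular}
s(\gamma,a)=\prod_\rho\frac{e^{\theta_\rho x_\rho}}{1-e^{x_\rho}},
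\qquad i(\gamma)=\prod_\rho\frac{-1}{x_\rho},
\qquad \theta_\rho=\lceil a(v_\rho)\rceil-a(v_\rho).
\end{equation}

\begin{lemma}\label{additive}
Let $C$ be a rational polyhedral convex cone, possibly containing a
line, and let $\gamma$ run over the maximal cones of a subdivision of
$C$ into pointed cones. If $C$ is pointed, then
$\sum_\gamma s(\gamma,a)=s(C,a)$ and $\sum_\gamma i(\gamma)=i(C)$.
Otherwise $\sum_\gamma i(\gamma)=0$.
\end{lemma}
\begin{proof}
This is standard; see \cite{brion88} and \cite[Chapters 5, 8,
13]{barvinok}. The indicator function of $C$ is the sum of those of
the $\gamma$, modulo cones of smaller dimension. Duality preserves
linear relations between indicator functions. So the indicator
function of $C^*$ is the sum of those of the $\gamma^*$, modulo cones
containing a line. Exponential sums and integrals are valuations which
vanish on polyhedra containing a line. Finally, if $C$ contains a
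line, then $C^*$ has measure zero.
\end{proof}

Let $b_\sigma$ be the sum of the primitive generators of the edges of
$\sigma$, with $b_{\{0\}}=0$. Fix a cone $\tau$ and an integer
$j\geq0$. Perform the star subdivisions of $\tau$ at the vectors
$b_\sigma$, for all faces $\sigma$ of dimension $>j$, in order of
decreasing dimension. Call the result $\tau^{(j)}$. By descending
induction on $j$, its cones are
\begin{equation}\label{cells}
\sigma+\R_+b_{\sigma_1}+\dots+\R_+b_{\sigma_r},
\end{equation}
where $\sigma\subsetneq\sigma_1\subsetneq\dots\subsetneq\sigma_r$ are
faces of $\tau$, $r\geq0$, $\dim\sigma\leq j$ and $\dim\sigma_k>j$ for
$k\geq1$. Each such cone contains at most one $j$-dimensional face of
$\tau$. The barycentric subdivision $\tau^{(0)}$ refines all the
$\tau^{(j)}$.

A \emph{flag from $\sigma$ to $\tau$}, written $F:\sigma\to\tau$, is a
chain $\sigma=\sigma_0\subset\dots\subset\sigma_r=\tau$ in which each
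cone is a facet of the next. Let $C_F$ be the corresponding cone
(\ref{cells}). If $j=\dim\sigma$, the $C_F$ are exactly the maximal
cones of $\tau^{(j)}$ which meet the relative interior of $\sigma$.

\begin{definition}\label{retraction}
For a flag $F:\sigma\to\tau$, let $r_F:\lin(\tau)\to\lin(\sigma)$ be
the linear map which is the identity on $\lin(\sigma)$ and sends each
of $b_{\sigma_1},\dots,b_{\sigma_r}$ to $b_\sigma$. Let $i_F$ be the
function $i(C_F/\sigma)$, pulled back to $\lin(\tau)$.
\end{definition}

Two cones $C_F$, $C_{F'}$ meet along the cone spanned by $\sigma$ and
their common vectors $b_{\sigma_k}$. Hence the maps $r_F$ glue to a
piecewise linear retraction
$$
r_\sigma:\bigcup_{F:\sigma\to\tau}C_F\longrightarrow\sigma .
$$
The subdivisions $\tau^{(j)}$ and the retractions $r_\sigma$ commute
with isomorphisms of cones, and with the replacement of $\tau$ by a
face. If $\tau$ is simplicial, each $r_F$ is the linear projection
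which kills the edges of $\tau$ outside $\sigma$.

\subsection{The intrinsic function of a cone}

\begin{definition}\label{defnu}
The meromorphic functions $\nu(\tau,a)$ on $\lin(\tau)\otimes\C$ are
defined, by induction on $\dim\tau$, by
\begin{equation}\label{recursion}
s(\tau,a)(\xi)=\sum_{\sigma}\ \sum_{F:\sigma\to\tau}
\nu(\sigma,a)(r_F\xi)\;i_F(\xi),
\end{equation}
where $\sigma$ runs over the faces of $\tau$. We put
$\nu(\tau)=\nu(\tau,0)$.
\end{definition}

The term $\sigma=\tau$ is $\nu(\tau,a)(\xi)$, so the definition makes
sense, and $\nu(\{0\})=1$. The function $\nu(\tau,a)$ depends on $a$
only modulo $M_\tau$, and it is preserved by every isomorphism of
marked cones. We shall see in Proposition \ref{subdivide} that it is
holomorphic at $0$, with rational Taylor coefficients.

\begin{example}\label{simplicial}\rm
Let $\tau$ be simplicial, let $x_\rho$ be the basis dual to the
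$v_\rho$, and let $\Gamma_\tau=N_\tau/\bigoplus\Z v_\rho$. Put
$\zeta_\rho(g)=\exp(2\pi\sqrt{-1}\,x_\rho(g))$ for $g\in\Gamma_\tau$,
and
$$
n(1,x)=\frac1{1-e^x}+\frac1x,\qquad
n(\zeta,x)=\frac1{1-\zeta e^x}\quad(\zeta\neq1).
$$
Then
$$
\nu(\tau)=\frac1{|\Gamma_\tau|}\sum_{g\in\Gamma_\tau}\prod_\rho
n(\zeta_\rho(g),x_\rho).
$$
Indeed $s(\tau,0)=|\Gamma_\tau|^{-1}\sum_g\prod_\rho
(1-\zeta_\rho(g)e^{x_\rho})^{-1}$. Separating the polar part of each
factor and expanding gives (\ref{recursion}), because
$$
\sum_{F:\sigma\to\tau}i_F=i(\tau/\sigma)=
\frac{|\Gamma_\sigma|}{|\Gamma_\tau|}
\prod_{\rho\not\subset\sigma}\frac{-1}{x_\rho}.
$$
For the cone spanned by $(1,0)$ and a primitive vector $(p,q)$ with
$q>0$, the value at $0$ is
$\frac14+\frac1{4q}\sum_{k=1}^{q-1}\cot\frac{\pi k}q\cot\frac{\pi kp}q$.
\end{example}

\subsection{Toroidal varieties}\label{toroidal}

Varieties are irreducible and defined over $\C$. Chow groups have
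rational coefficients. For a coherent sheaf ${\cal E}$ on $X$, we
denote by $\td({\cal E})\in A_*(X)_\Q$ its Riemann--Roch class, and we
put $\td(X)=\td(\CO_X)$. The map $\td$ commutes with proper
push-forward. It turns the tensor product with a vector bundle into
multiplication by the Chern character, and
$\td(X)=\Td(T_X)\cap[X]$ for smooth $X$ \cite[Theorem 18.3]{fulton}.

A \emph{toroidal variety} is a normal variety $X$ with a reduced
divisor $D$ satisfying the following condition. Each point $x$ has an
\'etale neighbourhood with a smooth morphism (a \emph{chart}) to some
$U_{\sigma}=\Spec\C[\sigma^*\cap M_{\sigma}]$, which sends $x$ to the
fixed point, and under which $D$ is the inverse image of the toric
boundary. We recall the basic facts from \cite[Chapter II]{KKMS} and
\cite{kato,niziol}.

The cone $\sigma=\sigma_x$ is intrinsic: $m\mapsto\divi\chi^m$
identifies $\sigma_x^*\cap M_{\sigma_x}$ with the monoid of \'etale
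germs at $x$ of effective Cartier divisors supported on $D$. In a
chart, the cones of the other points are faces of $\sigma_x$. The
connected components of the loci $\{x\,;\ \dim\sigma_x=j\}$ are the
\emph{strata}. They are smooth, of codimension $j$. The sheaf
$T_X^{\log}$ of vector fields tangent to $D$ is locally free.

Let $\CM_X$ be the \'etale sheaf of $\Q$-Cartier $\Q$-divisors
supported on $D$. Its stalk at $x$ is the space of rational linear
forms on $\sigma_x$. For a morphism $g:Z\to X$ there is a linear map
$$
c:H^0(Z,g^{-1}\CM_X)\longrightarrow\Pic(Z)\otimes\Q .
$$
To define it, note that the local equations of an integral section $m$
form a torsor under $g^{-1}\CO_X^*$, and hence give a line bundle on
$Z$. We choose the sign so that $c(m)=g^*\CO_X(-m)$ when $m$ is a
Cartier divisor on $X$. The map $c$ commutes with pull-back in $Z$,
and with pull-back of divisors under the modifications below.

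The subdivisions $\sigma_x^{(j)}$ commute with faces and isomorphisms.
So the toric modifications which they define in the charts glue to a
proper birational morphism $X^{(j)}\to X$. Each step
$X^{(j)}\to X^{(j+1)}$ is locally the identity or a star subdivision,
so the negative of its exceptional divisor is $\Q$-Cartier and
relatively ample. In particular $X^{(j)}$ is again a toroidal variety.
It is isomorphic to $X$ over the strata of codimension at most $j$.

The edges of a cone of $X^{(0)}$ come from faces of distinct
dimensions. Therefore the boundary components of $X^{(0)}$ have no
self-intersection, and $X^{(0)}$ has a toroidal resolution by
\cite[Chapter II, Theorem 11*]{KKMS}. After one more barycentric
subdivision we obtain a proper birational morphism $\pi:Y\to X$ with
the following properties.

\medskip

(a) $Y$ is smooth, and its boundary $\bigcup D_\rho$ has simple normal
crossings. Each nonempty intersection
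$Y_\beta=\bigcap_{\rho\in\beta}D_\rho$ is connected.

(b) In a small chart at $x\in X$, the map $\pi$ is the pull-back of
the toric morphism given by a unimodular subdivision $\Delta_x$ of
$\sigma_x$ which refines $\sigma_x^{(0)}$. In particular
$T_Y^{\log}=\pi^*T_X^{\log}$, and $\pi$ factors through morphisms
$\pi_j:Y\to X^{(j)}$.

\subsection{The normal classes of a stratum}

Let $O$ be a stratum of codimension $j$, and let $W$ be its closure in
$X^{(j)}$. The cone of $X^{(j)}$ at a point of $W$ has the form
(\ref{cells}) with $\dim\sigma=j$, and this face $\sigma$ is unique.
In a small chart, $W$ is the inverse image of the orbit closure of
$\sigma$. Hence $W$ is normal. The linear forms $m\circ r_\sigma$, for
$m\in M_\sigma\otimes\Q$, are the stalks of a subsheaf
$$
\CN_O\subset\CM_{X^{(j)}}|_W ,
$$
which is constant in each chart. Its monodromy preserves a cone and
its lattice, so it is finite.

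Choose a point of $O$ and call its cone $\sigma_O$. Choose a connected
Galois \'etale cover $W'\to W$, of degree $e$, on which $\CN_O$
becomes constant. A lift of the chosen point identifies
$H^0(W',\CN_O)$ with $M_{\sigma_O}\otimes\Q$. This gives a linear map
$c:M_{\sigma_O}\otimes\Q\to\Pic(W')\otimes\Q$. A formal power series
$f$ on $\lin(\sigma_O)$ with rational coefficients then defines an
operator $f(c)$ on $A_*(W')_\Q$, by first Chern classes.

\begin{definition}\label{cap}
Let $p:W'\to X$ be the natural map. We put
$$
f\cap[\bar O]=\frac1e\;p_*\big(f(c)\cap[W']\big)\in A_*(X)_\Q .
$$
\end{definition}

By the projection formula this does not depend on the cover. It does
not depend on the lift either, since two lifts differ by a deck
transformation. It equals $f(0)[\bar O]$ plus classes of smaller
dimension supported on $\bar O$.

\begin{example}\rm
Suppose that all cones of $X$ are simplicial and that the boundary
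components have no self-intersection. Let $D_\rho$ be those which
contain $O$; they are $\Q$-Cartier. Then $f\cap[\bar O]$ is obtained
by substituting $-D_\rho$ for the coordinate $x_\rho$ in $f$, and
intersecting with $\bar O$.
\end{example}

\section{A formula for the Todd class of a resolution}

Let $B$ be a $\Q$-Cartier $\Q$-divisor on $X$ supported on $D$. We
mark each cone $\sigma_x$ by the form $a_x$ such that
$B=-\divi\chi^{a_x}$ near $x$. Let $\pi:Y\to X$ be as in
\S\ref{toroidal}. Write $\pi^*B=-\sum a_\rho D_\rho$ and
$\theta_\rho=\lceil a_\rho\rceil-a_\rho$. Consider the power series
\begin{equation}\label{G}
G=\prod_\rho\frac{-x_\rho\,e^{\theta_\rho x_\rho}}{1-e^{x_\rho}} .
\end{equation}
It acts on $A_*(Y)_\Q$ through $x_\rho\mapsto-D_\rho$.

\begin{lemma}\label{push}
$\ \td(\CO_X(\lfloor B\rfloor))=e^B\Td(T_X^{\log})\cap\pi_*(G\cap[Y])$.
\end{lemma}
\begin{proof}
We have $R\pi_*\CO_Y(\lfloor\pi^*B\rfloor)=\CO_X(\lfloor B\rfloor)$.
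By flat base change it is enough to check this over $U_\sigma$. There
the sections of both sheaves are spanned by the $\chi^m$ with
$m\in a+\sigma^*$. The higher cohomology vanishes by Demazure's
theorem: on a toric variety whose fan has convex support, the
round-down of a nef $\Q$-Cartier invariant divisor has no higher
cohomology \cite[Theorem 9.3.5]{CLS}.

The exact sequence
$0\to T_Y^{\log}\to T_Y\to\bigoplus\CO_{D_\rho}(D_\rho)\to0$ gives
$$
\Td(T_Y)=\pi^*\Td(T_X^{\log})\prod_\rho\frac{D_\rho}{1-e^{-D_\rho}} .
$$
Moreover $\lfloor\pi^*B\rfloor=\pi^*B-\sum\theta_\rho D_\rho$. The
lemma follows from Riemann--Roch and the projection formula.
\end{proof}

We now expand $G$ along the strata of $Y$. Let $\Delta$ be a finite
simplicial complex, the empty face included. Let $R_\Delta$ be the
quotient of the power series ring over $\Q$ in the variables $x_\rho$,
one for each vertex, by the monomials whose support is not a face. For
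$\beta\in\Delta$ put $\delta_\beta=\prod_{\rho\in\beta}(-x_\rho)$. The
restriction $H|_\gamma$ of $H\in R_\Delta$ to a face $\gamma$ is
obtained by setting $x_\rho=0$ for $\rho\notin\gamma$. An element of
$R_\Delta$ is determined by its restrictions.

\begin{lemma}\label{expand}
Suppose that for each $\beta\in\Delta$ we are given linear forms
$y_\beta=(y_{\beta,\rho})_{\rho\in\beta}$ in $R_\Delta$, with
$y_{\beta,\rho}|_\beta=x_\rho$. Then every $H\in R_\Delta$ has a unique
expression
\begin{equation}\label{expansion}
H=\sum_{\beta\in\Delta}g_\beta(y_\beta)\,\delta_\beta ,
\end{equation}
where $g_\beta$ is a power series over $\Q$ in variables indexed by
$\beta$. The series $g_\gamma$ depends only on $H|_\gamma$ and on the
$y_\beta|_\gamma$ for $\beta\subset\gamma$. It converges near $0$ if
$H|_\gamma$ does.
\end{lemma}
\begin{proof}
The restriction of (\ref{expansion}) to $\gamma$ reads
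$$
g_\gamma\,\delta_\gamma=H|_\gamma-\sum_{\beta\subsetneq\gamma}
g_\beta(y_\beta|_\gamma)\,\delta_\beta .
$$
Assume that the corresponding equation holds for every proper face of
$\gamma$. Then the right side vanishes when any one variable $x_\rho$,
$\rho\in\gamma$, is set to $0$. So it is divisible by $\delta_\gamma$,
and the equation defines $g_\gamma$. All assertions follow by
induction.
\end{proof}

We apply this lemma first to a single marked cone $(\tau,a)$. Let
$\Delta$ be a unimodular subdivision of $\tau$ which refines
$\tau^{(0)}$. We regard it as a simplicial complex, and we regard
$x_\rho$ as the piecewise linear function which is $1$ at $v_\rho$ and
$0$ at the other generators.

For $\beta\in\Delta$, let $\sigma=\sigma(\beta)$ be the smallest face
of $\tau$ containing $\beta$. The positive quadratic form
$m\mapsto\sum m(v)^2$, where $v$ runs over the primitive generators of
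the edges of $\sigma$, gives by duality a canonical rational scalar
product on $\lin(\sigma)$. Let $q_\beta:\lin(\sigma)\to\lin(\beta)$ be
the orthogonal projection. Every cone $\gamma\in\Delta$ containing
$\beta$ meets the relative interior of $\sigma$, so it lies in some
$C_F$ with $F:\sigma\to\tau$. On these cones $\gamma$ we put
\begin{equation}\label{y}
y_{\beta,\rho}=x_\rho\circ q_\beta\circ r_\sigma\qquad(\rho\in\beta),
\end{equation}
where $x_\rho$ on the right is the coordinate on $\lin(\beta)$. This
function is linear on each such $\gamma$. It is therefore a linear
combination of the $x_{\rho'}$ with $\beta\cup\{\rho'\}\in\Delta$, and
it restricts to $x_\rho$ on $\beta$.

\begin{proposition}\label{subdivide}
Define $G\in R_\Delta$ by {\rm(\ref{G})}, with $\theta_\rho$ as in
{\rm(\ref{unimodular})}. Let $g_\beta$ be its coefficients with
respect to the forms {\rm(\ref{y})}, viewed as functions on
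$\lin(\beta)$. Then
$$
\nu(\tau,a)=\sum_{\beta\in\Delta,\ \dim\beta=\dim\tau}g_\beta .
$$
In particular $\nu(\tau,a)$ is holomorphic at $0$ and has rational
Taylor coefficients.
\end{proposition}
\begin{proof}
Let $\gamma$ run over the maximal cones of $\Delta$. Each restriction
to $\gamma$ is a function on $\lin(\gamma)=\lin(\tau)$. By
(\ref{unimodular}), $G|_\gamma/\delta_\gamma=s(\gamma,a)$, and
$\delta_\beta/\delta_\gamma=i(\gamma/\beta)$ for $\beta\subset\gamma$.
So Lemmas \ref{additive} and \ref{expand} give
$$
s(\tau,a)=\sum_\gamma\frac{G|_\gamma}{\delta_\gamma}
=\sum_{\beta\in\Delta}\ \sum_{\gamma\supset\beta}
g_\beta(y_\beta|_\gamma)\;i(\gamma/\beta).
$$
Fix $\beta$ and let $\sigma=\sigma(\beta)$. Each maximal
$\gamma\supset\beta$ lies in exactly one $C_F$ with $F:\sigma\to\tau$,
and then $g_\beta(y_\beta|_\gamma)$ is the function
$g_\beta(q_\beta r_F\xi)$. It depends on $\gamma$ only through $F$.
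Thus the contribution of $\beta$ is
$$
\sum_{F:\sigma\to\tau}g_\beta(q_\beta r_F\xi)
\sum_{\beta\subset\gamma\subset C_F}i(\gamma/\beta)(\xi).
$$
The cones $\gamma/\beta$ of the inner sum are the maximal cones of a
subdivision of the image of $C_F$ in $\lin(\tau)/\lin(\beta)$. Since
$\beta$ meets the relative interior of $\sigma$, this image contains
the subspace $\lin(\sigma)/\lin(\beta)$. If $\dim\beta<\dim\sigma$,
the inner sum is therefore $0$, by Lemma \ref{additive}. If
$\dim\beta=\dim\sigma$, then $q_\beta$ is the identity, the image is
$C_F/\sigma$, and the inner sum is $i_F$.

For a face $\sigma$ of $\tau$, let $\nu'(\sigma)$ be the sum of the
$g_\beta$ with $\beta\subset\sigma$ and $\dim\beta=\dim\sigma$. We have
shown that
$$
s(\tau,a)(\xi)=\sum_\sigma\sum_{F:\sigma\to\tau}
\nu'(\sigma)(r_F\xi)\,i_F(\xi).
$$
By Lemma \ref{expand}, the $g_\beta$ with $\beta\subset\sigma$ can be
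computed from the subdivision induced on $\sigma$. By induction on the
dimension, $\nu'(\sigma)=\nu(\sigma,a)$ for $\sigma\neq\tau$.
Comparison with (\ref{recursion}) gives $\nu'(\tau)=\nu(\tau,a)$.
\end{proof}

\section{A formula for the Todd class of a toroidal variety}

We write $(\sigma_O,a_O)$ for the marked cone at the chosen point of a
stratum $O$. The marked cones $(\sigma_x,a_x)$ are locally constant
along $O$, and $\nu$ is preserved by isomorphisms. So the class
$\nu(\sigma_O,a_O)\cap[\bar O]$ does not depend on the chosen point.

\begin{theorem}\label{main}
Let $X$ be a toroidal variety, and let $B$ be a $\Q$-Cartier
$\Q$-divisor supported on its boundary. Then, in $A_*(X)_\Q$,
\begin{equation}\label{mainformula}
\td(\CO_X(\lfloor B\rfloor))=e^B\,\Td(T_X^{\log})\cap
\sum_O\nu(\sigma_O,a_O)\cap[\bar O].
\end{equation}
Moreover, $\nu$ is the only assignment of rational formal power series
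to marked cones which is preserved by isomorphisms and satisfies
{\rm(\ref{mainformula})} for all $X$ and $B$.
\end{theorem}
\begin{proof}
By Lemma \ref{push}, we have to show that
\begin{equation}\label{goal}
\pi_*(G\cap[Y])=\sum_O\nu(\sigma_O,a_O)\cap[\bar O].
\end{equation}
Let $\Delta$ be the simplicial complex of the sets $\beta$ with
$Y_\beta\neq\emptyset$. The rule $x_\rho\mapsto-D_\rho$ defines a ring
homomorphism $R_\Delta\to A^*(Y)_\Q$, which sends $\delta_\beta$ to
$[Y_\beta]$.

\medskip

\emph{Step 1: the linear forms.} Let $\beta\in\Delta$. The open
stratum $Y_\beta^\circ$ of $Y_\beta$ is connected, so it maps into one
stratum $O$ of $X$. Let $j$ be the codimension of $O$; then
$j\geq|\beta|$. Let $W$ and $W'$ be as in Definition \ref{cap}. The
morphism $\pi_j$ maps $Y_\beta$ into $W$.

Let $z\in Y_\beta$ and $x=\pi(z)$. The cone of $Y$ at $z$ belongs to
$\Delta_x$, and $\beta$ singles out a face $\beta_z$ of it. The face
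$\sigma=\sigma(\beta_z)$ of $\sigma_x$ has dimension $j$, and the stalk
of $\CN_O$ at $\pi_j(z)$ is $M_\sigma\otimes\Q$. For $\rho\in\beta$,
the elements $x_\rho\circ q_{\beta_z}$ of these stalks are constant in
each chart. Hence they define a global section
$$
n_{\beta,\rho}\in H^0(Y_\beta,\pi_j^{-1}\CN_O).
$$
Let $y_{\beta,\rho}$ be its image in $H^0(Y_\beta,\CM_Y|_{Y_\beta})$
under pull-back of divisors. The sheaf $\CM_Y$ is the direct sum of
the constant sheaves $\Q$ on the divisors $D_{\rho'}$, and the
nonempty sets $Y_\beta\cap D_{\rho'}$ are connected. So
$y_{\beta,\rho}$ is a linear combination of the $x_{\rho'}$ with
$\beta\cup\{\rho'\}\in\Delta$. On each cone it is given by (\ref{y}).
As an operator on $A_*(Y_\beta)_\Q$, it is $c(n_{\beta,\rho})$.

Expand $G$ by Lemma \ref{expand} with respect to these forms. We obtain
\begin{equation}\label{sumbeta}
\pi_*(G\cap[Y])=\sum_{\beta\in\Delta}
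\pi_*\big(g_\beta(c(n_\beta))\cap[Y_\beta]\big).
\end{equation}

\emph{Step 2: push-forward of one term.} The fibre product
$Y_\beta\times_WW'$ is an \'etale cover of $Y_\beta$ of degree $e$. Let
$Z$ be one of its connected components, with projection
$u_Z:Z\to W'$. Since $\CN_O$ is constant on $W'$, the pull-back of
$n_{\beta,\rho}$ to $Z$ comes from an element
$m_{Z,\rho}\in M_{\sigma_O}\otimes\Q$. By the projection formula, the
term of (\ref{sumbeta}) indexed by $\beta$ is
\begin{equation}\label{oneterm}
\frac1e\sum_Zp_*\big(g_\beta(c(m_Z))\cap u_{Z*}[Z]\big).
\end{equation}
If $|\beta|<j$, then $\dim Z>\dim W'$, and (\ref{oneterm}) is zero.

\medskip

\emph{Step 3: the remaining terms.} Fix $O$, with chosen point $x$, and
consider all $\beta$ lying over $O$ with $|\beta|=j$. By property (b),
the union of their open strata $Y_\beta^\circ$ is a finite \'etale
cover of $O$. Its fibre over $x$ is the set of maximal cones of
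$\Delta_x$. The monodromy acts on this set through its linear action
on $\sigma_x$, so the cover becomes trivial after pull-back to $W'$.
Consequently the pairs $(\beta,Z)$ correspond bijectively to the
maximal cones $\beta'\in\Delta_x$. Each $u_Z$ is birational, and the
$m_{Z,\rho}$ are the coordinates of the unimodular cone $\beta'$.

The faces of $\beta'$ are identified with the faces of $\beta$. Under
this identification, the restriction of $G$ and the restrictions of
the forms $y$ are those used in Proposition \ref{subdivide} for
$(\sigma_x,a_x)$ and $\Delta_x$. By Lemma \ref{expand}, $g_\beta$ is
therefore the coefficient $g_{\beta'}$ of that proposition. So the
terms (\ref{oneterm}) lying over $O$ add up to
$$
\Big(\sum_{\beta'}g_{\beta'}\Big)\cap[\bar O]
=\nu(\sigma_O,a_O)\cap[\bar O].
$$
This proves (\ref{goal}).

\medskip

\emph{Step 4: uniqueness.} Let $f$ be the difference of two solutions.
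Since $e^B\Td(T_X^{\log})$ is invertible, we have
$\sum_Of(\sigma_O,a_O)\cap[\bar O]=0$ for all $X$ and $B$. Suppose
that $f(\tau,a)\neq0$, with $d=\dim\tau$ minimal. Let
$T\simeq(\C^*)^d$ be the torus of $U_\tau$, and let
$$
X_n=\big(U_\tau\times(\C^{n+1}\setminus0)^d\big)/T .
$$
This is a toroidal variety, and $-\divi\chi^a$ induces a divisor $B$
on it. Only the closed stratum contributes to the sum. Its normal
classes $c(m)$ are, up to a common sign, the classes of the line
bundles associated with the characters $m$. In each codimension, the
Chow group of $X_n$ for large $n$ is the equivariant Chow group of
$U_\tau$ \cite{EG}. So a nonzero polynomial in the characters
annihilates the class of the fixed point in $A_*^T(U_\tau)_\Q$. This
contradicts the localization theorem, by which push-forward from the
fixed locus becomes an isomorphism when the nonzero characters are
inverted \cite[\S2.3]{brion97}.
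\end{proof}

\begin{corollary}
If $X$ is complete and $E$ is a vector bundle on $X$, then
$$
\chi\big(X,E\otimes\CO_X(\lfloor B\rfloor)\big)=\sum_O\int
\operatorname{ch}(E)\,e^B\,\Td(T_X^{\log})\cap
\big(\nu(\sigma_O,a_O)\cap[\bar O]\big).
$$
\end{corollary}

For example, let $X$ be a toroidal compactification of a neat
arithmetic quotient of a bounded symmetric domain, let $E$ be the
canonical extension of an automorphic bundle, and let $B=0$. The open
stratum gives the number computed by the proportionality theorem of
\cite{mumford}. The other strata give the exact boundary correction,
with no smoothness assumption on the cone decomposition.

\begin{example}\rm
Let $X$ be the toric quadric $z_1z_3=z_2z_4$ in $\PP_4$, and let $\tau$
be the cone of its node. Then $T_X^{\log}$ is trivial. We take the
degree of (\ref{intro}). Each of the four smooth fixed points gives
$\frac18$. The invariant surfaces give $0$, since $\nu(\R_+)$ has no
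quadratic term. For each of the eight invariant lines, the linear term
of $\nu$ is $-(x_1+x_2)/24$, and $-c(x_1+x_2)$ has degree $1$. For a
line avoiding the node, this is the degree of its normal bundle. For a
line $D_1\cap D_2$ through the node, $-c(x_1+x_2)$ is the class
$D_1+D_2+E$ on the blow-up of the node, with exceptional divisor $E$,
and this is the hyperplane class. Hence
$$
\nu(\tau)(0)=1-\frac48-\frac8{24}=\frac16 .
$$
\end{example}

\begin{remark}\rm
The proof of (\ref{mainformula}) uses only three properties of the
retractions $r_\sigma$: they are the identity on $\sigma$, they are
rational linear maps to $\lin(\sigma)$ on each $C_F$, and they agree
from chart to chart. On a toric variety, or a bundle of toric
varieties associated with a torus bundle, one may use instead the
orthogonal projections for a fixed rational scalar product. Since
$\sum_Fi_F=i(\tau/\sigma)$, the recursion (\ref{recursion}) is then the
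one of \cite{EML}. The normal classes become characters, and one
recovers the equivariant formula of \cite{BV}.
\end{remark}

\section{An invariant local Euler--Maclaurin formula}

Let $M$ be a lattice with dual $N$, and let $\p\subset M\otimes\R$ be a
rational polytope of full dimension. For a face $\f$, including $\p$
itself, let $\sigma_\f\subset N\otimes\R$ be its inner normal cone.
All points of $\f$ restrict to the same linear form $a_\f$ on
$\lin(\sigma_\f)$.

Fix $\f$ and write $\sigma=\sigma_\f$. Let $F$ run over the flags from
$\sigma$ to the normal cones of the vertices of $\f$, and let $w_F$ be
the vertex at which $F$ ends. The cones $C_F/\sigma$ are the maximal
cones of a complete simplicial fan. This fan is projective, because it
is obtained from the normal fan of $\f$ by star subdivisions.

Consider the vector space of families $P=(p_F)$ of points of
$M\otimes\R$ such that $p_F$ and $p_{F'}$ agree on $C_F\cap C_{F'}$. By
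projectivity, the families in some nonempty open subset are the
vertex sets of convex polytopes parallel to $\f$, with normal cones
$C_F+\lin(\sigma)$. For these polytopes, Brion's formula
\cite{brion88} reads
\begin{equation}\label{virtual}
\int_Pe^{\la m,\xi\ra}dm=\sum_Fe^{\la p_F,\xi\ra}\,i_F(\xi),
\end{equation}
where the measure is normalized by $M\cap\lin(\sigma)^\perp$. Each
homogeneous component in $\xi$ of the right side is polynomial in $P$.
Hence, for a polynomial $\varphi$, the integral $\int_P\varphi$
extends uniquely to a polynomial function of the family $P$, and
(\ref{virtual}) remains true for all $P$. This is the integral over a
virtual polytope, in the sense of \cite{KP}.

\begin{definition}
For a linear form $h$ on $\lin(\sigma_\f)$, let $\f(h)$ be the virtual
polytope $(w_F+h\circ r_F)_F$.
\end{definition}

Thus $\f(0)=\f$. If $\p$ is simple and $h$ is small, $\f(h)$ is the
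face obtained by moving inwards each facet $\rho$ through $\f$ by the
lattice distance $h(v_\rho)$, and leaving the other facets fixed. A
power series on $\lin(\sigma_\f)$ is the symbol of a differential
operator in $h$ with constant coefficients.

\begin{theorem}\label{EMLtheorem}
For every rational polytope $\p$ of full dimension and every
polynomial $\varphi$,
$$
\sum_{m\in\p\cap M}\varphi(m)=
\sum_{\f}\nu(\sigma_\f,a_\f)\Big(\frac{\partial}{\partial h}\Big)
\int_{\f(h)}\varphi\;\bigg|_{h=0}.
$$
The operator attached to $\f$ depends only on the isomorphism class of
$\sigma_\f$, marked by $a_\f$ modulo $M_{\sigma_\f}$. Each term is
unchanged when $\p$, $\f$ and $\varphi$ are transformed by an affine
automorphism of $M$.
\end{theorem}
\begin{proof}
Brion's theorem \cite{brion88} gives
$$
\sum_{m\in\p\cap M}e^{\la m,\xi\ra}
=\sum_we^{\la w,\xi\ra}\,s(\sigma_w,w)(\xi),
$$
where $w$ runs over the vertices of $\p$. The marked faces of
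$(\sigma_w,w)$ are the $(\sigma_\f,a_\f)$ with $w\in\f$. Insert
(\ref{recursion}) and collect the terms belonging to one face $\f$.
By (\ref{virtual}), their sum is
$$
\sum_Fe^{\la w_F,\xi\ra}\,\nu(\sigma_\f,a_\f)(r_F\xi)\,i_F(\xi)
=\nu(\sigma_\f,a_\f)\Big(\frac{\partial}{\partial h}\Big)
\int_{\f(h)}e^{\la m,\xi\ra}dm\;\bigg|_{h=0}.
$$
The formula follows by comparing Taylor coefficients in $\xi$. The
other assertions hold because Definitions \ref{retraction} and
\ref{defnu} use only the cones, their lattices and their markings.
\end{proof}

\end{document}
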